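# Resurgence of Gevrey solutions of nonlinear differential and difference equations

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that a formal power series solution of an analytic differential or difference equation is resurgent as soon as its Borel transform converges. No condition is placed on the rank, the levels or the linear part, and the coefficients may themselves be resurgent. The proof rests on a notion of size of a path for which the classical majorant inequality for convolution holds on every sheet. For systems of rank one we also obtain exponential growth on every sheet. An example shows that the accelerated Borel transforms at higher levels need not be endlessly continuable.

## 1. Introduction

Écalle's resurgent analysis [E] studies a series $\varphi=\sum_{j\ge0}\varphi_jx^{-j}$ through its Borel transform

$$\mathcal B\varphi=\varphi_0\delta+\hat\varphi,\qquad \hat\varphi(\xi)=\sum_{j\ge1}\varphi_j\frac{\xi^{j-1}}{(j-1)!}.$$

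The series is *Gevrey-1* if $\hat\varphi$ converges. It is *resurgent* if $\hat\varphi$ is moreover endlessly continuable, in the sense of [CNP] and [KS]. Products of series become convolutions, so nonlinear problems require control of the analytic continuation of convolution products. This was developed in [S1], [S2], [OD] and [KS], and more recently in geometric form in [N].

Resurgence of formal solutions of analytic equations is a guiding principle of [E], but complete proofs have required restrictions. Linear systems of level one are treated in [LR], and certain linear systems with several levels in [R]. For the nonlinear system

$$\frac{d\Phi}{dx}=F(x^{-1},\Phi),\tag{1.1}$$

Costin [Co1] described the Borel transform under non-resonance conditions, along paths crossing at most one Stokes line. Kamimoto [K] proved resurgence when $F$ is convergent and $\det\partial_\Phi F(0,0)\ne0$, together with the analogue for difference equations; see [K2] for transseries. To our knowledge, [K] is the most general result with a complete proof for nonlinear systems. Its method is an iteration starting from $(\xi+\partial_\Phi F(0,0))^{-1}$, which needs this matrix to be holomorphic at the origin.

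We ask whether any hypothesis is needed beyond the convergence of the Borel transform. Consider the equations

$$\frac{d\Phi}{dx}=x^rF(x^{-1},\Phi),\tag{1.2}$$

$$\Phi(x+1)=x^rF(x^{-1},\Phi(x)),\tag{1.3}$$

$$G\Big(x^{-1},\big(\Phi^{(i)}(x+a_j)\big)_{0\le i\le i_0,\ 1\le j\le j_0}\Big)=0.\tag{1.4}$$

In the first two, $r\ge0$ is an integer and $F\in\mathbb C^n\{x^{-1},\Phi\}$ is arbitrary. In the third, $\Phi$ is scalar, $G$ is any nonzero convergent series, and the $a_j\in\mathbb C$ are distinct.

**Theorem 1.1.** *Let $\Phi$ be a formal power series in $x^{-1}$, without constant term, that solves (1.2), (1.3) or (1.4).*

1. *$\Phi$ is resurgent if and only if it is Gevrey-1. This remains true when $F$ or $G$ has resurgent coefficients.*
2. *Let $k>0$ be rational, with $k\le1$ if the equation contains a nonzero shift. Then $\Phi$ is resurgent in the variable $x^k$ if and only if it is Gevrey of order $1/k$.*

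The terms are made precise in Sections 2 and 6, where the singular points are also located. A formal solution of (1.2) is always Gevrey of order $1/k_1$, where $k_1$ is the smallest level of the linearized system, and it converges if there is no level [B]. Thus **every formal power series solution of a meromorphic differential system is resurgent in its first critical variable**. Part 1 also shows that a Gevrey-1 series which is differentially algebraic over the resurgent series is resurgent.

Our second result concerns growth at infinity. For linear systems it is part of the summable-resurgence proved in [LR].

**Theorem 1.2.** *Let $\Phi$ be a Gevrey-1 solution of (1.1) without constant term, with $F$ convergent. Let $\gamma$ be an infinite allowed path ending with a half-line whose direction is not that of a nonzero eigenvalue of $-\partial_\Phi F(0,0)$. Then $\hat\Phi$ has at most exponential growth along $\gamma$.*

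The Gevrey hypothesis is automatic when $\det\partial_\Phi F(0,0)\neq0$. No non-resonance condition is needed.

For a system with several levels, one would next like the accelerated Borel transforms to be endlessly continuable too. This is false.

**Proposition 1.3.** *There is a polynomial system of the form (1.2), with two levels, whose formal solution has a second Borel transform with a natural boundary along a ray issuing from the origin.*

We do not treat shifts with $k>1$, or the continuation of accelerated Borel transforms inside their sectors.

The proofs use several known ideas. The vector field that deforms the contours comes from [S1], [S2], [OD] and [KS], and the monotonicity behind Proposition 3.3 appears in [K, (6.2)]. Exponentially weighted $L^1$ norms are used as in [Co1], and we subtract a long truncation of the solution as in [M]. There are two new ingredients. The first is the majorant inequality of Theorem 3.4. The second is an a priori bound for the radius of convergence of the solution at the end of each path, which replaces iteration.

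The article is organized as follows.

- Section 2 recalls discrete filtered sets and formal operators.
- Section 3 introduces the size of a path and proves the majorant inequality.
- Section 4 continues Gevrey solutions of an equation in normal form.
- Section 5 reduces general equations to that form.
- Sections 6, 7 and 8 prove Theorem 1.1, Theorem 1.2 and Proposition 1.3, respectively.

## 2. Preliminaries

### 2.1. Discrete filtered sets

A *discrete filtered set* (d.f.s.) is an increasing family $\Omega=(\Omega_L)_{L\ge0}$ of finite subsets of $\mathbb C$ with $\rho(\Omega):=\sup\{L\mid\Omega_L=\emptyset\}>0$. The d.f.s. $\Omega^{*\infty}$ consists, at level $L$, of the nonempty sums $\sum\omega_i$ with $\omega_i\in\Omega_{L_i}$ and $\sum L_i\le L$. We call $\Omega$ *stable* if $\Omega=\Omega^{*\infty}$. Let $\overline{\mathcal S}_\Omega$ be the closure of $\{(\lambda,\omega)\mid\omega\in\Omega_\lambda\}$ in $\mathbb R\times\mathbb C$. We give this space the norm $\max(|\lambda|,|\xi|)$.

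A *path* is a 1-Lipschitz map $\gamma:[0,\ell]\to\mathbb C$ with $\gamma(0)=0$. It is *allowed* if $\tilde\gamma(t):=(t,\gamma(t))\notin\overline{\mathcal S}_\Omega$ for all $t$. Since $\overline{\mathcal S}_\Omega$ is preserved by increasing $\lambda$, these are the allowed paths of [KS], up to parametrization. We write $f(\gamma)$ for the value at $\gamma(\ell)$ of the continuation of a germ $f$ along $\gamma$.

A series is *$\Omega$-resurgent* if $\hat\varphi$ continues along all allowed paths. These series form the space $\mathscr R_\Omega$. A series is resurgent if and only if it belongs to some $\mathscr R_\Omega$ [KS].

Let $\mathscr R_\Omega\{Y\}$ consist of the series $H=\sum H_\alpha Y^\alpha$ with $H_\alpha\in\mathscr R_\Omega$ and $\mathcal BH_\alpha=c_\alpha\delta+\hat H_\alpha$ that have the following property. For all $d,L>0$ there is $C$ such that

$$|c_\alpha|+|\hat H_\alpha(\gamma)|\le C^{1+|\alpha|}$$

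whenever $\ell\le L$ and $\tilde\gamma$ stays at distance at least $d$ from $\overline{\mathcal S}_\Omega$. This space increases with $\Omega$ and contains $\mathbb C\{x^{-1},Y\}$ and $\mathscr R_\Omega[Y]$. Having *resurgent coefficients* means belonging to such a space.

**Definition 2.1.** Let $\Omega'$ be a d.f.s. and let $Z\subset\mathbb C$ be closed and discrete. Put

$$R_0=\min\big(\rho(\Omega'),\ \inf\{|\omega|\mid\omega\in Z\setminus\{0\}\}\big)\in(0,\infty].$$

For $0<R\le R_0$, let $\Xi_L$ consist of $\Omega'_L$, of the $\omega\in Z$ with $0<|\omega|\le L$, and of $0$ if $0\in Z$ and $L\ge2R$. We set $\Omega[R]=\Xi^{*\infty}$ and $\langle\Omega',Z\rangle=\Omega[R_0]$.

The next lemma is the classical deformation of the convolution contour ([E], [S1]).

**Lemma 2.2.** *Let $\gamma_s(t)$ be Lipschitz on $[0,1]\times[0,\ell]$, with $\gamma_s(0)=0$, $\gamma_0=0$ and $\gamma_1=\gamma$. Suppose that $f$ continues along every $\gamma_s$ and $g$ along every $\gamma-\gamma_s$. Then $f*g$ continues along $\gamma$, and*

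$$(f*g)(\gamma)=\int_0^1f(\gamma_s)\,g(\gamma-\gamma_s)\,\partial_s\gamma_s(\ell)\,ds.$$

*Proof.* For $\xi$ near $\gamma(t)$, integrate $f(\xi')g(\xi-\xi')\,d\xi'$ along $s\mapsto\gamma_s(t)+s(\xi-\gamma(t))$, using the branches reached at time $t$. This defines a germ at $\gamma(t)$. By Cauchy's theorem the germs for nearby values of $t$ agree. For $t=0$ the germ is $f*g$. ∎

### 2.2. Formal operators

Put $D=-d/dx$. Let $\mathcal K$ be the ring of formal microdifferential operators $\sum_{i\ge i_1}x^{-i}p_i(D)$ with coefficients $p_i$ meromorphic on $\mathbb C$ (cf. [SKK]). The product is determined by

$$p(D)\,a(x)=\sum_{j\ge0}\frac{D^ja}{j!}\,p^{(j)}(D).$$

A Neumann series inverts every nonzero element, so $\mathcal K$ is a skew field. Using powers of $x^{-1/q}$ instead gives a skew field $\mathcal K_q$. Operators with entire coefficients act on formal series, and $\mathcal B(p(D)\varphi)=p(\xi)\mathcal B\varphi$ for $\varphi\in\mathbb C[[x^{-1}]]$. The shift by $a$ is $e^{-aD}$.

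For an invertible matrix $\mathcal L$ over $\mathcal K_q$, let $Z(\mathcal L)$ be the set of all poles of the coefficients of $\mathcal L^{-1}$. If $\mathcal L$ has entire coefficients, this set is closed and discrete. Indeed, Gaussian elimination inverts finitely many elements, and each inversion creates new poles only at the zeros of one leading coefficient. If moreover $\mathcal L=P(D)+O(x^{-1/q})$ with $\det P\not\equiv0$, then

$$Z(\mathcal L)\subset\{\det P=0\}.\tag{2.1}$$

A *convergent symbol* is a function $\sum_i u^ip_i(\xi)$ holomorphic on $\{|u|<u_0\}\times\mathbb C$ for some $u_0>0$. It defines the operator $\sum_ix^{-i}p_i(D)$. We denote by $\mathcal D_\Omega\subset\mathcal K$ the ring generated by these operators and by $\mathscr R_\Omega$.

## 3. Size of paths and convolution products

In this section $\Omega$ is stable and $0<2\rho<\rho(\Omega)$. We put

$$S=\{0\}\cup\overline{\mathcal S}_\Omega,\qquad\eta=\operatorname{dist}(\cdot,S).$$

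The function $\eta$ is 1-Lipschitz, and it is subadditive because $S+S\subset S$. Along any path, $\eta(\tilde\gamma(t))\le t$, with equality for $t\le\rho$.

**Definition 3.1.** The *size* of an allowed path is $\mu(\gamma)=\ell$ if $\ell\le\rho$, and otherwise

$$\mu(\gamma)=\rho\exp\int_\rho^\ell\frac{dt}{\eta(\tilde\gamma(t))}.$$

Replacing $\rho$ by a smaller number does not change $\mu$. We write $\mu(t)$ for the size of $\gamma|_{[0,t]}$.

**Lemma 3.2.**

1. *We have $\mu(t)\ge t$ and $\mu'(t)\ge1$. For $t\ge\rho$ we have $\eta(\tilde\gamma(t))\ge\rho^2/\mu(t)$.*
2. *Given $m<m'$, there is $\epsilon>0$ such that prolonging an allowed path of size at most $m$ during a time $\epsilon$ gives an allowed path of size at most $m'$.*
3. *A germ that continues along all allowed paths of size at most $m$ is bounded on them.*

*Proof.* We have $\mu'=\mu/\eta$, $\eta\le t$ and $(\eta\mu)'\ge-\mu+\mu=0$, which gives (1). It follows that $\mu'\le\max(1,\mu^2/\rho^2)$, and that a path cannot reach $\overline{\mathcal S}_\Omega$ while its size stays bounded. This gives (2). By (1) and the Arzelà–Ascoli theorem, the allowed paths of size at most $m$ form a compact family. The value $f(\gamma)$ is continuous on it, whence (3). ∎

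**Proposition 3.3.** *For every allowed path $\gamma$ there is a family $\gamma_s$ as in Lemma 2.2 with $\gamma-\gamma_s=\gamma_{1-s}$. After reparametrization each $\gamma_s$ is allowed, and*

$$\mu(\gamma_s)\le s\,\mu(\gamma),\qquad|\partial_s\gamma_s(\ell)|\le\mu(\gamma).$$

*Proof.* Define $\zeta_s(t)=(\lambda_s(t),\gamma_s(t))$ by $\zeta_s=s\tilde\gamma$ for $t\le\rho$. For $t\ge\rho$, let it solve

$$\dot\zeta_s=w(t,\zeta_s)\,\dot{\tilde\gamma},\qquad w(t,\zeta)=\frac{\eta(\zeta)}{\eta(\zeta)+\eta(\tilde\gamma(t)-\zeta)}.\tag{3.1}$$

The case $\ell\le\rho$ is immediate, so let $\ell>\rho$. The denominator is at least $\eta(\tilde\gamma(t))>0$. The identity

$$\frac a{a+b}-\frac{a'}{a'+b'}=\frac{a(b'-b)+b(a-a')}{(a+b)(a'+b')}\tag{3.2}$$

shows that $w$ is Lipschitz in $\zeta$ with constant $1/\eta(\tilde\gamma(t))$. Hence (3.1) has a unique solution on $[\rho,\ell]$. Uniqueness gives $\zeta_0=0$ and $\tilde\gamma-\zeta_s=\zeta_{1-s}$, and Gronwall's lemma gives

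$$|\zeta_s(t)-\zeta_{s'}(t)|\le\mu(t)\,|s-s'|.\tag{3.3}$$

Let $s>0$. Since $|\frac d{dt}\eta(\zeta_s)|\le\eta(\zeta_s)/\eta(\tilde\gamma)$, the function $\eta(\zeta_s)$ stays positive. Thus $\dot\lambda_s=w>0$ and $|\dot\gamma_s|\le\dot\lambda_s$, so $\gamma_s$ is an allowed path when parametrized by $\lambda_s$. Its size is

$$s\rho\exp\int_\rho^\ell\frac{\dot\lambda_s\,dt}{\eta(\zeta_s)}=s\rho\exp\int_\rho^\ell\frac{dt}{\eta(\zeta_s)+\eta(\zeta_{1-s})}\le s\,\mu(\gamma).\qquad∎$$

For $0<M\le\infty$, let $\mathcal A_M$ be the space of germs that continue along all allowed paths of size less than $M$. For $m<M$ put

$$|f|_m=\sup\{|f(\gamma)|\mid\mu(\gamma)\le m\}.$$

By Lemma 3.2 and Weierstrass' theorem, these seminorms make $\mathcal A_M$ a Fréchet space on which differentiation is continuous. Let $\mathscr R^M=\mathcal B^{-1}(\mathbb C\delta\oplus\mathcal A_M)$, so that $\mathscr R^\infty=\mathscr R_\Omega$.

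**Theorem 3.4.** *If $f,g\in\mathcal A_M$, then $f*g\in\mathcal A_M$ and*

$$|f*g|_m\le\int_0^m|f|_{m'}\,|g|_{m-m'}\,dm'.\tag{3.4}$$

*Proof.* If $\mu(\gamma)\le m$, Lemma 2.2 and Proposition 3.3 give $|(f*g)(\gamma)|\le m\int_0^1|f|_{sm}|g|_{(1-s)m}\,ds$. ∎

In particular,

$$|f_1*\dots*f_j|_m\le\frac{m^{j-1}}{(j-1)!}\prod_i|f_i|_m.\tag{3.5}$$

The same seminorm appears on both sides, whereas the estimates of [KS] and [K, Theorem 3.9] pass to a larger domain on the right.

**Corollary 3.5.** *The ring $\mathcal D_\Omega$ acts on $\mathscr R^M$. Let $H\in\mathscr R_\Omega\{Y\}$, and let $y$ have entries in $\mathscr R^M$ without constant term. Then the series $H(x,y)$ converges in $\mathscr R^M$. If $M=\infty$, then $H(x,y+Y)\in\mathscr R_\Omega\{Y\}$.*

*Proof.* By Lemma 3.2(1), the condition defining $\mathscr R_\Omega\{Y\}$ says that $|c_\alpha|+|\hat H_\alpha|_m\le C_m^{1+|\alpha|}$ for every $m$. For a convergent symbol, $\sup_{|\xi|\le m}|p_i|\le C_m^{1+i}$. The factorial in (3.5) makes all the series converge. For the last assertion, use also $\binom{\alpha+\beta}{\beta}\le2^{|\alpha|+|\beta|}$. ∎

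## 4. Analytic continuation of Gevrey solutions

Let $\Omega'$ be stable. We consider the system

$$P(D)v=x^{-1}\mathcal N(v),\qquad\mathcal N(v)=f+\mathbf Cv+\mathbf K\,H(x,\mathbf Bv).\tag{4.1}$$

Here $P$ is a square matrix of entire functions, invertible outside a closed discrete set $Z$. The entries of $f$ lie in $\mathscr R_{\Omega'}$, those of $H$ in $\mathscr R_{\Omega'}\{Y\}$, and those of the matrices $\mathbf B,\mathbf C,\mathbf K$ in $\mathcal D_{\Omega'}$. The origin may belong to $Z$.

**Theorem 4.1.** *Every Gevrey-1 solution $v\in x^{-1}\mathbb C^n[[x^{-1}]]$ of (4.1) is $\langle\Omega',Z\rangle$-resurgent.*

Choose a finite $R\in(0,R_0]$ such that $\hat v$ is holomorphic for $|\xi|<R$. We use Section 3 with $\Omega=\Omega[R]$ and $2\rho<R$.

**Lemma 4.2.** *Let $0<d\le\rho$, and let $\gamma$ be allowed with $\ell\le\rho$ or $\eta(\tilde\gamma(\ell))\ge d$. Then either $\operatorname{dist}(\gamma(\ell),Z)\ge d/2$, or $\gamma$ lies in the disc $|\xi|\le R-d/4$.*

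*Proof.* The second alternative holds if $\ell\le\rho$. Otherwise, suppose $|\gamma(\ell)-\omega|<d/2$ with $\omega\in Z$. If $\omega\neq0$, then $(\ell+d/2,\omega)\in S$, which contradicts $\eta\ge d$. So $\omega=0$. Since $(\max(\ell,2R),0)\in S$, we must have $\ell\le2R-d$. Therefore

$$|\gamma(t)|\le\min(t,\ \ell-t+d/2)\le R-d/4.\qquad∎$$

We now introduce seminorms that control Taylor coefficients. Given an integer $J\ge0$ and reals $\tau,\nu>0$, put $\varepsilon=\tau+1/\nu$ and

$$[g]_m=\sup_{\mu(\gamma)\le m}\sum_{j=0}^J|g^{(j)}(\gamma)|\frac{\tau^j}{j!},\qquad
\|\varphi\|_m=|\varphi_0|+\tau[\hat\varphi]_0+\int_0^me^{-\nu m'}[\hat\varphi]_{m'}\,dm'.$$

These are continuous seminorms on $\mathcal A_M$ and $\mathscr R^M$ for $m<M$. For vectors we add the seminorms of the entries.

**Lemma 4.3.** *For $\varphi,\psi\in\mathscr R^M$ and $m<M$,*

$$\|\varphi\psi\|_m\le\|\varphi\|_m\|\psi\|_m,\qquad\|x^{-1}\|_m\le\varepsilon,\qquad[1*\mathcal B\varphi]_m\le e^{\nu m}\|\varphi\|_m.$$

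*Proof.* We have

$$(g_1*g_2)^{(j)}=g_1^{(j)}*g_2+\sum_{i+i'=j-1}g_1^{(i)}(0)\,g_2^{(i')}.$$

Use the contour of Proposition 3.3 for all $j$ at once, together with $j!\ge i!\,i'!$. This yields

$$[g_1*g_2]_m\le\int_0^m[g_1]_{m'}[g_2]_{m-m'}\,dm'+\tau[g_1]_0[g_2]_m.$$

Integrating against $\tau\delta_0+e^{-\nu m}dm$ gives the first inequality. The second follows from $[1]_m=1$, and the third from taking $g_2=1$. ∎

*Proof of Theorem 4.1.* Let $M$ be the supremum of the $M'$ with $\hat v\in\mathcal A_{M'}$. Then $M\ge R$ and $\hat v\in\mathcal A_M$. Suppose that $M<\infty$. By Corollary 3.5, $\mathcal N(v)$ has entries in $\mathscr R^M$, and the identity

$$P(\xi)\hat v=1*\mathcal B\mathcal N(v)\tag{4.2}$$

holds along all allowed paths of size less than $M$. Below, $\varepsilon$ is sufficiently small, and all constants are independent of $J,\tau,\nu$ and $m<M$.

*Step 1: the nonlinear term.* By Lemma 3.2(2) and Cauchy's inequalities, $[\hat a]_M\le2|\hat a|_{M+1}$ for $a\in\mathscr R_\Omega$. Hence $\|H_\alpha\|_m\le C^{1+|\alpha|}$, and $\|a\|_m$ is bounded for each fixed $a\in\mathscr R_\Omega$. For entire $p$, Leibniz' rule gives

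$$\|p(D)\varphi\|_m\le2\sup_{|\xi|\le M+1}|p|\cdot\|\varphi\|_m.$$

Since $\|x^{-i}\|_m\le\varepsilon^i$, each convergent symbol defines a uniformly bounded operator. So does each element of $\mathcal D_\Omega$. By Lemma 4.3 there are therefore $c,C_1>0$ such that

$$\|v\|_m\le c\quad\Longrightarrow\quad\|\mathcal N(v)\|_m\le C_1.\tag{4.3}$$

*Step 2: division by $P$.* Lemma 4.2 applies to all allowed paths of size less than $M$, with $d=\min(\rho,\rho^2/M)$. In its first alternative, $P^{-1}$ is uniformly bounded on the disc of radius $d/4$ about $\gamma(\ell)$, and we use (4.2). In the second, $\hat v$ is uniformly bounded on the disc of radius $d/8$ about $\gamma(\ell)$. Cauchy's inequalities give

$$[\hat v]_m\le C_2+C_2[1*\mathcal B\mathcal N(v)]_m,\qquad[\hat v]_0\le C_2.\tag{4.4}$$

Integrating and using Lemma 4.3, we obtain

$$\|v\|_m\le C_2\,\varepsilon\,\big(1+\|\mathcal N(v)\|_m\big).\tag{4.5}$$

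*Step 3: a uniform radius of convergence.* Fix $\tau$ and $\nu$ so that $C_2\varepsilon(1+C_1)\le c/2$. Then $\|v\|_0\le c/2$. By (4.3) and (4.5), $\|v\|_m\le c$ implies $\|v\|_m\le c/2$. Since $\|v\|_m$ is continuous in $m$, we get $\|v\|_m\le c/2$ for all $m<M$ and all $J$. Now (4.3), (4.4) and Lemma 4.3 give

$$[\hat v]_m\le C_2+C_1C_2e^{\nu M}.$$

Letting $J\to\infty$, we see that the continuation of $\hat v$ has radius of convergence at least $\tau$ at the end of every allowed path of size less than $M$.

Since $\mu'\ge1$, an allowed path of size less than $M+\tau$ consists of a path of size less than $M$ followed by an arc of length less than $\tau$. Thus $\hat v\in\mathcal A_{M+\tau}$, a contradiction. This proves that $v$ is $\Omega[R]$-resurgent.

Finally, $\Omega[R]_L\subset\{0\}$ for $L<R_0$. Segments from the origin of length less than $R_0$ are therefore allowed, and $\hat v$ is holomorphic for $|\xi|<R_0$. If $R_0=\infty$ we are done. Otherwise we repeat the argument with $R=R_0$. ∎

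## 5. Reduction to the normal form

Let $\Omega'$ be stable, and write $\mathscr R=\mathscr R_{\Omega'}$ and $\mathcal D=\mathcal D_{\Omega'}$. Consider $n$ equations in $n$ unknowns,

$$G(x,\mathbf A\Phi)=0,\tag{5.1}$$

where $G\in\mathscr R\{Y\}^n$ and $\mathbf A$ is a rectangular matrix over $\mathcal D$. The linearization along a solution $\Phi\in x^{-1}\mathbb C^n[[x^{-1}]]$ is

$$\mathcal L=\partial_YG(x,\mathbf A\Phi)\,\mathbf A.$$

**Theorem 5.1.** *Suppose that $\Phi$ is Gevrey-1 and that $\mathcal L$ is invertible over $\mathcal K$. Then $\Phi$ is $\langle\Omega',Z\rangle$-resurgent for every closed discrete $Z\supset Z(\mathcal L)$.*

**Lemma 5.2.** *We have $x\mathcal Dx^{-1}\subset\mathcal D$. An element of $\mathcal D$ that is $O(x^{-j})$ belongs to $x^{-j}\mathcal D$.*

*Proof.* The first assertion holds on generators because $xp(D)x^{-1}=p(D)+p'(D)x^{-1}$. Hence $x^{-1}\mathcal D$ is a two-sided ideal of $\mathcal D$. Modulo this ideal, every generator is of the form $p(D)$ with $p$ entire. For $a\in\mathscr R$, this follows from $\mathcal B(x(a-a_0))=\hat a(0)\delta+\hat a'$. So every element of $\mathcal D$ has this form modulo the ideal. This proves the second assertion for $j=1$, and the general case follows by induction. ∎

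*Proof of Theorem 5.1.* Write $\mathcal L^{-1}=\sum_{i\ge-\kappa}x^{-i}p_i(D)$ with $\kappa\ge0$. By Weierstrass' theorem, choose a scalar entire function $P$ that vanishes only on $Z$ and makes $P^{(j)}p_i$ entire for $j\le\kappa$ and $i\le0$. Then

$$P(D)\mathcal L^{-1}=x^\kappa K+O(x^{-1}),$$

where $K$ is a finite sum of terms $x^{-i}\tilde p_i(D)$ with $i\ge0$ and $\tilde p_i$ entire. In particular $K$ is a matrix over $\mathcal D$. Since $\mathcal L=O(1)$,

$$x^\kappa K\mathcal L=P(D)+O(x^{-1}).\tag{5.2}$$

Put $N=\kappa+1$ and write $\Phi=\Phi_{\le N}+x^{-N}v$, where $\Phi_{\le N}$ is the truncation at order $N$. The series $v$ is Gevrey-1 and has no constant term. Set

$$y=\mathbf A\Phi_{\le N},\qquad\mathbf B=x^N\mathbf Ax^{-N},\qquad\mathcal L_N=\partial_YG(x,y)\mathbf A.$$

By Corollary 3.5 and Lemma 5.2, $\mathbf B$ and $\mathcal L_N$ are matrices over $\mathcal D$. Taylor's formula turns (5.1) into

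$$G(x,y)+\mathcal L_Nx^{-N}v+x^{-2N}H(x,\mathbf Bv)=0,\qquad H\in\mathscr R\{Y\}^n.$$

We apply $x^{N+\kappa}K$ and examine the three terms.

- Since $\mathcal L_N=\mathcal L+O(x^{-N-1})$, formula (5.2) also holds for $\mathcal L_N$. By Lemma 5.2, $x^{N+\kappa}K\mathcal L_Nx^{-N}=P(D)-x^{-1}\mathbf C$ with $\mathbf C$ over $\mathcal D$.
- We have $x^{N+\kappa}Kx^{-2N}=-x^{-1}\mathbf K$, where $\mathbf K=-x^{2N}Kx^{-2N}$ is a matrix over $\mathcal D$.
- The entries of $x^{N+\kappa}KG(x,y)$ lie in $x^{N+\kappa}\mathscr R$. They are $O(x^{-1})$, because the other two terms are. So this vector equals $-x^{-1}f$ with $f\in\mathscr R^n$.

Thus $v$ satisfies (4.1), and Theorem 4.1 applies. ∎

## 6. Applications to differential and difference equations

Let $k=q/q'$ and $z=x^k$. A series in $x^{-1}$ is a series in $z^{-1/q}$, so it has a unique *rank reduction*

$$\Phi=\sum_{j=0}^{q-1}z^{-j/q}\Phi_j(z),\qquad\Phi_j\in\mathbb C^n[[z^{-1}]].$$

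It is Gevrey of order $1/k$ exactly when all the $\Phi_j$ are Gevrey-1. We call it *resurgent in $z$* if all the $\Phi_j$ are resurgent. Remark 6.3 shows that the usual ramified Borel transform is then endlessly continuable.

In this section $D$ and $\mathcal K_q$ refer to the variable $z$. We have $\partial_x=-kz^{1-1/k}D$. The shift $E_a$ by $a$ in $x$ is the substitution $z\mapsto z+b$ with $b=(z^{1/k}+a)^k-z$. For $k\le1$ we have $b\in\mathbb C\{z^{-1/q}\}$, so $E_a$ is the element of $\mathcal K_q$ with symbol $e^{-b\xi}$. Put $\mathbb F=\mathbb C((x^{-1}))$.

**Lemma 6.1.** *If the $c_{ij}\in\mathbb F$ are not all zero, then $\sum c_{ij}\partial_x^iE_{a_j}$ is nonzero in $\mathcal K_q$.*

*Proof.* The operator sends $x^{-N}$ to $\sum_j\pi_j(N)(x+a_j)^{-N}$, where the $\pi_j$ are polynomials over $\mathbb F$, not all zero. Over a field of characteristic zero, an exponential polynomial with distinct nonzero bases cannot vanish for all $N\ge1$. ∎

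*Proof of Theorem 1.1.* Resurgent series are Gevrey by definition. We prove the converse, writing (1.2) and (1.3) as $x^{-r}\vartheta\Phi-F=0$ with $\vartheta=\partial_x$ or $E_1$.

*Step 1: the linearization $\mathcal L$ is invertible.* For (1.2) and (1.3), $\mathcal L=x^{-r}(\vartheta I-A(x))$, where $A(x)$ is a matrix over $\mathbb F$. Comparing degrees in $\vartheta$ shows that $\vartheta I-A$ has zero left kernel over the Ore domain $\mathbb F[\vartheta]$. It is therefore invertible over the skew field of fractions of that domain. This skew field embeds in $\mathcal K_q$ by Lemma 6.1.

For (1.4), let $y=(\Phi^{(i)}(x+a_j))_{i,j}$. The series $G(x^{-1},y+Y)$ is nonzero, so some derivative $\partial_Y^\beta G$ does not vanish at $y$. Take $|\beta|$ minimal, and note that $|\beta|\ge1$. Replace $G$ by $\partial_Y^{\beta'}G$, where $\beta'\le\beta$ and $|\beta'|=|\beta|-1$. Then $\Phi$ is still a solution, and $\partial_YG\neq0$ at $y$. By Lemma 6.1, $\mathcal L$ is a nonzero element of the skew field $\mathcal K_q$.

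For $k=1$, Theorem 5.1 now applies, with resurgent coefficients allowed. This proves part 1.

*Step 2: rank reduction.* Write $\Phi$ as a polynomial in $x^{-1}$ plus $x^{-N}u$, with $u=O(z^{-1})$ and $N$ large. The equation becomes

$$\tilde G(z^{-1/q},\mathbf Au)=0,$$

with $\tilde G$ convergent and linearization $\mathcal Lx^{-N}$. The entries of $\mathbf A$ are of the form $\partial_x^iE_ax^{-N}$. For $N$ large they lie in the ring generated by $D$, $\mathbb C\{z^{-1/q}\}$ and the shifts that occur.

Left multiplication on the free right $\mathcal K$-module $\mathcal K_q=\bigoplus_{j<q}z^{-j/q}\mathcal K$ defines a ring homomorphism $\iota:\mathcal K_q\to\operatorname{Mat}_q(\mathcal K)$. It describes the action of an operator on rank reductions, and it creates no new poles. The identities

$$Dz^{-j/q}=z^{-j/q}\Big(D+\frac j{qz}\Big),\qquad E_az^{-j/q}=z^{-j/q}(1+b/z)^{-j/q}E_a$$

show that $\iota$ sends the above generators to matrices of operators with convergent symbols.

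Hence $(u_0,\dots,u_{q-1})$ is a Gevrey-1 solution of a system (5.1) of size $nq$, with $\Omega'$ empty. Its linearization $\iota(\mathcal Lx^{-N})$ is invertible, and the poles of the inverse lie in $Z(\mathcal L)$. Theorem 5.1 proves part 2. ∎

The proof shows that each $\Phi_j$ is $\langle\Omega',Z\rangle$-resurgent for any closed discrete $Z\supset Z(\mathcal L)$. Here $\Omega'$ is the d.f.s. of the coefficients, which is empty when they are convergent. For systems we can make $Z$ explicit.

**Proposition 6.2.**

1. *Let $k=1$, $r=0$ and $A_0=\partial_\Phi F(0,0)$. One may take $Z=\{\det(\xi+A_0)=0\}$ for (1.2), and $Z=\{\det(e^{-\xi}-A_0)=0\}$ for (1.3).*
2. *For (1.2) in general, let $\Lambda_1,\dots,\Lambda_n$ be the determining polynomials of the linearized system. One may take*
$$Z=\{\omega\in\mathbb C\mid\Lambda_i=-\omega x^k+o(x^k)\text{ for some }i\}.$$

*Proof.* Part 1 is (2.1). For part 2 we use the Hukuhara–Turrittin theorem [W]. After a further ramification, a formal meromorphic gauge transformation brings the linearized system to the form

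$$\partial_z-\operatorname{diag}(d\Lambda_i/dz)-\Gamma/z,$$

where $\Gamma$ is constant and commutes with $\operatorname{diag}(\Lambda_i)$. If $d\Lambda_i/dz$ is unbounded, the leading coefficient of the corresponding block is a nonzero constant, and its inverse has no poles. Otherwise $d\Lambda_i/dz\to-\omega$, the leading coefficient is $\omega-\xi$, and (2.1) applies. ∎

When $\det\partial_\Phi F(0,0)\ne0$, part 1 gives exactly the filtered sets of [K, Theorems 7.4 and 7.5].

**Remark 6.3.** The ramified Borel transform of $\Phi$ in $z$ is

$$\hat\Phi_0+\sum_{j=1}^{q-1}\frac{\xi^{j/q-1}}{\Gamma(j/q)}*\mathcal B\Phi_j.$$

It continues along every allowed path $\gamma$ that does not return to the origin. To see this, write $\zeta=(\lambda,\xi)$ and replace $\eta(\tilde\gamma(t)-\zeta)$ in (3.1) by $|\gamma(t)-\xi|$. The denominator is at least $\eta(\lambda,\gamma(t))$, which has a positive lower bound for $\rho\le t\le\ell$ and $0\le\lambda\le t$. Gronwall's lemma shows that the resulting $\gamma_s$ are allowed and that $|\gamma(t)-\gamma_s(t)|\ge c(1-s)$ for $t\ge\rho$. The contours in the proof of Lemma 2.2 then continue the convolution with the integrable kernel $\xi^{j/q-1}$.

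## 7. Exponential growth on every sheet

In Theorem 1.2, allowed paths are those of $\Omega=\langle\emptyset,Z\rangle$, where $Z$ is the spectrum of $-A_0$ and $A_0=\partial_\Phi F(0,0)$. By Proposition 6.2, $\Phi$ is $\Omega$-resurgent.

*Proof of Theorem 1.2.* Write $\Phi=x^{-1}(\Phi_1+v)$, where $\Phi_1$ is now the coefficient of $x^{-1}$. Equation (1.1) becomes

$$P(D)v=x^{-1}H(x^{-1},v),\qquad P(\xi)=-\xi-A_0,$$

with $H$ convergent. It suffices to bound $\hat v$, since $\hat\Phi=\Phi_1+1*\hat v$.

Let $\theta$ be the direction of the half-line. Choose $c\in(0,1)$ with $\operatorname{Re}(e^{-i\theta}\omega)\le c|\omega|$ for all $\omega\in Z$, and put

$$h(\lambda,\xi)=\tfrac12\max\big(0,\ \operatorname{Re}(e^{-i\theta}\xi)-c\lambda\big).$$

This function is subadditive and 1-Lipschitz, and it vanishes on $S$. In particular $h\le\eta$. Write $h(\gamma)=h(\tilde\gamma(\ell))$.

*Step 1: a larger family of paths.* Fix $M>0$. Consider the pairs $(\gamma,T)$ with $\mu(\gamma)\le M$ and $T\ge0$, subject to $h(\gamma)>0$ if $T>0$. Such a pair stands for $\gamma$ followed by the segment of length $T$ in the direction $\theta$. This path is allowed, because $h$ increases at the rate $(1-c)/2$ along the segment. Define

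$$\mu^*(\gamma,T)=\mu(\gamma)\big(1+T/h(\gamma)\big),\qquad\mu^*(\gamma,0)=\mu(\gamma).$$

Since $h(\gamma)\le\mu(\gamma)$, we have $\mu^*\ge\ell+T$.

Put $d_0=\min(\rho,\rho^2/M)$. We have $\eta\ge d_0$ for $\rho\le t\le\max(\ell,\rho)$. A time $t'$ later,

$$\eta\ge\max\big(d_0-t',\ (1-c)t'/2\big).$$

Hence $\eta\ge d:=(1-c)d_0/4$ at all times $t\ge\rho$, on all these paths. Those with $\mu^*\le m$ therefore have bounded size, and

$$|f|^*_m=\sup\{|f(\gamma,T)|\mid\mu^*(\gamma,T)\le m\}$$

is a continuous seminorm on $\mathcal A_\infty$.

*Step 2: the majorant inequality.* Given a pair with $T>0$, take $\gamma_s$ from Proposition 3.3 and put

$$w_s=\frac{h(\gamma_s)}{h(\gamma_s)+h(\gamma_{1-s})}.$$

The denominator is at least $h(\gamma)$. The pairs $(\gamma_s,w_sT)$ belong to our family and form a deformation as in Lemma 2.2. They satisfy

$$\mu^*(\gamma_s,w_sT)\le s\,\mu^*(\gamma,T).$$

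By (3.2) and (3.3), their end points are Lipschitz in $s$ with constant $\mu(\gamma)+T\mu(\gamma)/h(\gamma)=\mu^*(\gamma,T)$. So (3.4) holds for $|\cdot|^*_m$, for every $m\ge0$.

*Step 3: the estimate.* The matrix $P^{-1}$ is bounded on $\{\operatorname{dist}(\xi,Z)\ge d/2\}$. Lemma 4.2, with $R=R_0$, therefore gives

$$|\hat v|^*_m\le C+C\,|1*\mathcal BH(x^{-1},v)|^*_m\tag{7.1}$$

with $C$ independent of $m$. If $R_0=\infty$, then $\hat v$ is entire, $Z=\{0\}$, and (7.1) is immediate.

The seminorms

$$\|\varphi\|^*_m=|\varphi_0|+\int_0^me^{-\nu m'}|\hat\varphi|^*_{m'}\,dm'$$

are submultiplicative, and $\|x^{-1}\|^*_m\le1/\nu$. Since $H$ converges, there are $c_1,C_1>0$ such that $\|v\|^*_m\le c_1$ implies $\|H(x^{-1},v)\|^*_m\le C_1$, for all $m$ and all large $\nu$. By (7.1), it then also implies $\|v\|^*_m\le C(1+C_1)/\nu$.

Fix $\nu$ so large that this is at most $c_1/2$. By continuity in $m$, we get $\|v\|^*_m\le c_1/2$ for every $m$. Then (7.1) yields

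$$|\hat v|^*_m\le C+CC_1e^{\nu m}.$$

Finally, $h$ is eventually positive along the given infinite path. Cut the path at such a point of its half-line, call the initial part $\gamma_0$, and take $M=\mu(\gamma_0)$. Since $\mu^*(\gamma_0,T)$ is an affine function of $T$, the theorem follows. ∎

## 8. A natural boundary at a higher level

For a solution with two levels, the second Borel transform is obtained from the first by acceleration. Its Laplace transform in the second critical variable is the multisum ([MR], [B]). We use the following gap theorem [CL]:

> If $0<\lambda_1<\lambda_2<\cdots$ satisfy $\lambda_n/n\to\infty$ and $\inf(\lambda_{n+1}-\lambda_n)>0$, then the line of convergence of $\sum a_ne^{-\lambda_n\sigma}$ is a natural boundary.

A barrier in the Borel plane for a difference equation of level $1^+$ was found in [Co2].

*Proof of Proposition 1.3.* Consider the system

$$\frac{dW}{dt}=1+4t^2W-2tW^2,\qquad\frac{dV}{dt}=4t^3(W^2-2tW-V).$$

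It has a formal solution $W=-\frac1{4t^2}+\cdots$, $V=\frac1{2t}+\cdots$. The determining polynomials are $\frac43t^3$ and $-t^4$, so the levels are $3$ and $4$.

Put $x=t^2$ and $z=t^4$. The function $w=W-t$ satisfies $dw/dx=x-w^2$. By the classical Borel summation of the Airy series, its sum for $t>0$ is $\mathrm{Ai}'(x)/\mathrm{Ai}(x)$. The second equation reads $dV/dz+V=g$, with $g=-dw/dx$. The second Borel transform of $V$ is therefore

$$\hat V(\zeta)=\frac{\hat g(\zeta)}{1-\zeta},$$

where $\hat g$ is the inverse Laplace transform in $z$ of the function $g$.

The zeros $-b_n$ of $\mathrm{Ai}$ satisfy $b_n=(3\pi(4n-1)/8)^{2/3}(1+O(n^{-2}))$ [O]. Hadamard's factorization gives

$$g=\sum_n(x+b_n)^{-2}=\int_0^\infty s\,\Theta(s)e^{-s\sqrt z}\,ds,\qquad\Theta(s)=\sum_ne^{-b_ns}.$$

The function $\Theta$ is holomorphic for $\operatorname{Re}s>0$, and is $O(|s|^{-3/2})$ on closed subsectors. The inverse Laplace transform of $e^{-s\sqrt z}$ is $\frac s{2\sqrt\pi}\zeta^{-3/2}e^{-s^2/4\zeta}$. Hence

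$$\hat g(\zeta)=\frac{\zeta^{-3/2}}{2\sqrt\pi}\,I(\zeta),\qquad I(\zeta)=\int_0^\infty s^2\Theta(s)e^{-s^2/4\zeta}\,ds.$$

Since $I(1)>0$, the function $\hat V$ has a pole at $1$, so the second level does occur. Rotating the ray of integration continues $I$ to $|\arg\zeta|<3\pi/2$.

For $\sigma>0$, the difference $I(e^{i\pi}\sigma)-I(e^{-i\pi}\sigma)$ is an integral over two rays $\arg s=\pm\beta$, with $\pi/4<\beta<\pi/2$. We integrate term by term, using the second derivative in $b$ of

$$\int_{-i\infty}^{i\infty}e^{-bs+s^2/4\sigma}\,ds=2i\sqrt{\pi\sigma}\,e^{-b^2\sigma}.$$

This gives

$$I(e^{i\pi}\sigma)-I(e^{-i\pi}\sigma)=-4i\sqrt\pi\,\sigma^{3/2}\big(2\sigma U'(\sigma)+U(\sigma)\big),\qquad U(\sigma)=\sum_ne^{-b_n^2\sigma}.$$

By analytic continuation, the identity holds for $\operatorname{Re}\sigma>0$.

Suppose that $I$ continued across some point of the ray $\arg\zeta=3\pi/2$. The function $I(e^{-i\pi}\sigma)$ is holomorphic near $\arg\sigma=\pi/2$, so $2\sigma U'+U$ would continue across a nonzero point of the imaginary axis. Solving this linear equation, so would $U$. But $b_n^2$ is asymptotic to a multiple of $n^{4/3}$, and $b_{n+1}^2-b_n^2\to\infty$. This contradicts the gap theorem.

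Thus the ray $\arg\zeta=3\pi/2$ is a natural boundary of $\hat V$. Arbitrarily short paths reach it, so $\hat V$ is not endlessly continuable. ∎

By Theorem 1.1, the same formal solution is resurgent in its first critical variable $t^3$.
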